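\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amscd,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\FF}{{\mathbb F}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\cp}{{\mathbb C}\operatorname{P}}
\newcommand{\hp}{{\mathbb H}\operatorname{P}}
\newcommand{\Pol}{{\mathcal P}}
\newcommand{\Rel}{{\mathcal R}}

\title{A homotopy classification result for Zoll manifolds
of quaternionic type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $M$ be a 1-connected Zoll manifold with the integral cohomology
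ring of $\hp^n$, $n\geq 6$. We determine the homotopy type of $M$ up to
a torsion class in the attaching map of the top cell, and we bound the
order of this class explicitly. When $n\equiv 3$ mod $4$ and no odd
prime $p$ satisfies $p(p-1)\mid 2n$, the class vanishes and $M$ is
homotopy equivalent to $\hp^n$. These $n$ have positive density and
include all primes $n\equiv 3$ mod $4$ from $7$ on. The proof uses the
negative bundles in the free loop space, Steenrod operations and the
map which doubles a loop.
\end{abstract}

\section{Introduction}

This paper is a study of the homotopy type of Zoll manifolds. By a Zoll
manifold we mean a closed Riemannian manifold on which all geodesics are
periodic with the same least period. The geodesics need not be simple.

By the theorem of Bott and Samelson, a 1-connected Zoll manifold has the
integral cohomology ring of a compact rank one symmetric space, see
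\cite{Bo}, \cite{Sam}, \cite[Chapter 7]{Be} and the introduction to
\cite{RW}. It is conjectured to be diffeomorphic to that space, but the
Bott--Samelson theorem has remained the best general result \cite{Ma}.
For spheres and complex projective spaces the cohomology ring determines
the homotopy type. For $\hp^n$ it does not, so here even the homotopy
version of the conjecture needs an argument. We prove this version in
infinitely many dimensions.

More is known for Blaschke manifolds, the Zoll manifolds whose
injectivity radius equals their diameter. In the quaternionic case their
homotopy type was determined by Sato \cite{Sat}, see also \cite{Mc}, and
the recent preprint \cite{OAI} proves that they are symmetric spaces.
The cut locus of a Blaschke manifold has a very special structure, which
is not available for a general Zoll manifold. Three ingredients take its
place here.

First, the prime geodesics have index three in the free loop space. Their
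negative bundle gives a map $P$ from the unit tangent bundle to
$BS^3=\hp^\infty$, and the attaching map of this bundle gives relations
in the cohomology of the manifold of geodesics. The idea of computing
that ring by equivariant Morse theory goes back to Reznikov's work on
volumes \cite{Re}, and $O(2)$-equivariant Morse theory is also the tool
of Radeschi and Wilking \cite{RW}.

Secondly, we show that $P$ is an isomorphism on $H^4$. We do this one
prime at a time. A Whitehead product handles the prime two, and the
Steenrod operation $P^1$ handles the odd primes below $4n-1$. For the
larger primes we compare the prime geodesics with their double covers.
This identifies the manifold minus a point with $\hp^{n-1}$.

Thirdly, we have to attach the top cell. The ambiguity lies in
$\pi_{4n-2}(S^3)$, a group which is unknown in general. Modulo reversal
of geodesics, the sphere bundle of the negative bundle approximates the
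classifying space of a two-torus extended by inversion. At an odd prime,
each circle in this torus gives a map from $\hp^{n-1}$ to the manifold.
The obstructions to extending these maps over $\hp^n$ are different
multiples of one class, and comparing two of them removes the ambiguity.
This is modelled on the recognition of $BS^3$ by its maximal torus
\cite{Rec}, \cite{McG}.

To state the outcome, put
\[
d_n=\frac{4}{\gcd(4,n+1)}
\prod_{\substack{p\text{ odd prime}\\ p(p-1)\mid 2n}}p .
\]
We prove in Theorem \ref{main} that a 1-connected Zoll manifold with the
cohomology ring of $\hp^n$, $n\geq 6$, is homotopy equivalent to
\[
\hp^{n-1}\cup_{\gamma+\epsilon}e^{4n}\quad\text{with}\quad d_n\epsilon=0,
\]
where $\gamma$ is the Hopf map. So it is always homotopy equivalent to
$\hp^n$ after inverting $d_n$. No localization is needed when $d_n=1$,
that is for $n=7,11,19,23,31,35,43,47,\dots$.

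\begin{remark}
Closed manifolds with the cohomology ring of $\hp^2$ but another homotopy
type were found in \cite{EK}. For general $n$ one gets complexes with the
ring of $\hp^n$ by adding torsion classes to $\gamma$, or as skeleta of
the exotic classifying spaces in \cite{Rec}. We do not settle the
homotopy problem for all $n$: when $d_n>1$ we do not know whether
$\epsilon$ can be removed. We make no claim about the homeomorphism type.
\end{remark}

{\bf Notation:} From now on $M$ is a 1-connected Zoll manifold with
geodesics of length one and $H^*(M;\ZZ)=\ZZ[x]/(x^{n+1})$, where $|x|=4$
and $n\geq 6$. The unit tangent bundle is $\pi:SM\to M$. Both $M$ and
$SM$ are 3-connected. We let $z\in H^4(\hp^\infty;\ZZ)$ be the generator
for which the adjoint bundle has $p_1=4z$. A map $g$ from $\hp^j$ to $M$
has degree $d$ if $g^*x=dz$, and similarly for maps to $\hp^\infty$.
We write $X_{(p)}$ for the Bousfield--Kan $\ZZ_{(p)}$-completion of $X$,
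which is the usual localization when $X$ is 1-connected.

\section{Results via the first negative bundle}

The Euler characteristic of $M$ is $n+1$. So the even cohomology of $SM$
is $\ZZ[x]/((n+1)x^n,x^{n+1})$, and the odd cohomology has one $\ZZ$ in
each of the degrees $4n+3,4n+7,\dots,8n-1$. Over a field there is a
further odd class, in degree $4n-1$, exactly when the characteristic
divides $n+1$.

The geodesic flow is a free circle action on $SM$. The quotient $Z$ is a
1-connected closed manifold of dimension $8n-2$. Let $L\to Z$ be the
complex line bundle with $S(L)=SM$ and put $u=c_1(L)$.

\begin{lemma}
\label{cohZ}
The ring $H^*(Z;\ZZ)$ is torsion free. It is generated by $u$ and any
class which pulls back to $x$ on $SM$, and its Poincar\'e series is
\[
\frac{(1-t^{4n})(1-t^{4n+4})}{(1-t^2)(1-t^4)}.
\]
With any coefficients, multiplication by $u$ is injective on $H^j(Z)$ for
$j\leq 4n-4$ and for $j=4n$. It is injective on $H^{4n-2}(Z;\FF_p)$ if
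$p\nmid n+1$.
\end{lemma}

\begin{proof}
Use the Gysin sequence of $SM\to Z$ over a field. It shows that the Betti
numbers $b_j(Z)$ with $j\leq 4n-2$ are independent of the field and vanish
for $j$ odd. By Poincar\'e duality the same holds for $j\geq 4n$. The Euler
characteristic then shows that $b_{4n-1}(Z)$ is independent of the field,
and over $\QQ$ the Gysin sequence gives $b_{4n-1}(Z)=0$. So the integral
cohomology is free and concentrated in even degrees. The cokernel of $u$
is therefore the even cohomology of $SM$, and the kernel of $u$ on
$H^j(Z)$, $j$ even, is $H^{j+1}(SM)$. The statements follow.
\end{proof}

Let $\Lambda$ be the Hilbert manifold of $H^1$-loops $\RR/\ZZ\to M$. The
group $O(2)$ acts by reparametrization and preserves the energy
$E(c)=\int|\dot c|^2$. We use equivariant Morse--Bott theory as in
\cite{K}, \cite{RW}. Apart from the constant loops $M$, the critical
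manifolds are the manifolds $S_j\cong SM$ of $j$-fold covered geodesics.
They have energy $j^2$ and are non-degenerate. If $i$ is the index of
$S_1$, then $S_j$ has index $ji+(j-1)(4n-1)$, see \cite{GH} and
\cite[Section 2]{MS}. Hence the first non-zero mod two homology group of
$(\Lambda,M)$ is in degree $i$. Since
$\pi_*(\Lambda,M)\cong\pi_*(\Omega M)$ we get $i=3$. So $S_1$ and $S_2$
have index $3$ and $4n+5$.

Let $\tilde\xi\to SM$ be the negative bundle of $S_1$. The set $\{E<1\}$
deforms equivariantly onto $M$, so there is an $O(2)$-equivariant
characteristic map
\[
\chi:(D(\tilde\xi),S(\tilde\xi))\to(\Lambda,M).
\]
It is the inclusion of $S_1$ on the zero section, and it gives an
equivariant equivalence $M\cup_\chi D(\tilde\xi)\simeq\{E<4\}$. Dividing
by the circle we get a 3-plane bundle $\xi\to Z$. Put
\[
\rho:Y=S(\xi)\to Z,\qquad \tilde Y=S(\tilde\xi),\qquad W=S(L\oplus\xi).
\]
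Reversal of loops induces a free involution $r$ of $Z$ and of $Y$.

\begin{lemma}
\label{spheres}
There is a map $\Phi:W\to M$ which restricts to $\pi$ on $S(L)$ and to a
generator of $\pi_4(M)$ on each fibre. Its restriction $\sigma:Y\to M$
satisfies $\sigma r=\sigma$, and the following square commutes up to
homotopy:
\begin{equation}
\label{square}
\begin{CD}
\tilde Y @>>> SM\\
@VVV @VV{\pi}V\\
Y @>{\sigma}>> M.
\end{CD}
\end{equation}
Furthermore, integration along the fibre gives $\rho_*\sigma^*x=\pm u$.
\end{lemma}

\begin{proof}
The space $W$ is the quotient of $D(\tilde\xi)=S(L)\times_Z D(\xi)$ in
which the circle orbits on the boundary are collapsed. On the boundary,
$\chi$ takes values in the constant loops and so is $O(2)$-invariant.
Thus $w\mapsto\chi(w)(0)$ defines a map $\Phi$ with $\Phi|S(L)=\pi$ and
$\sigma r=\sigma$. The two projections from
$\tilde Y=S(L)\times_Z S(\xi)$ are homotopic in the fibrewise join $W$,
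which gives (\ref{square}).

The restriction of $\chi$ to a fibre $D^3$ generates
$\pi_3(\Lambda,M)\cong\pi_3(\Omega M)$. By equivariance, the restriction
of $\Phi$ to the corresponding fibre $S^4$ is the adjoint of this map, so
it generates $\pi_4(M)$. Finally, $Y\subset W$ is the transverse zero set
of a section of the pullback of $L$. So up to sign $\rho_*\sigma^*x$ is
the integral of $u\,\Phi^*x$ along the fibres of $W$, which is $\pm u$.
\end{proof}

\begin{definition}
Let $P:SM\to BS^3$ classify a spin structure on $\tilde\xi$. Define the
integer $k$ by $P^*z=kx$, so that $p_1(\tilde\xi)=4kx$. We choose the sign
of $x$ such that $k\geq 0$, and then orient $\xi$ such that
$\rho_*\sigma^*x=u$.
\end{definition}

Let $e\in H^2(Y;\ZZ)$ be the Euler class of the tangent bundle along the
fibres. Then $e^2=p_1(\xi)$ and $\rho_*e=2$, and the fibrewise antipodal
map $A$ satisfies $A^*e=-e$. With $2$ inverted, $H^*(Y)$ is free over
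$H^*(Z)$ on $1$ and $e$. Put $a=\sigma^*x$ and $b=A^*a$. Then there is a
class $\beta\in H^4(Z;\ZZ[1/2])$ with
\[
a=\beta+eu/2,\qquad b=\beta-eu/2.
\]
By (\ref{square}), $\beta$ pulls back to $x$ on $SM$. Hence
\begin{equation}
\label{esquare}
e^2=4k\beta+\lambda u^2\quad\text{for some }\lambda\in\ZZ[1/2].
\end{equation}
We also use these formulas to define $a$, $b$ and $e$ formally, in a
quadratic extension of the polynomial ring $\ZZ[1/2][u,\beta]$. Then
$h_j=a^j+a^{j-1}b+\dots+b^j$ is a polynomial in $u$ and $\beta$, namely
\begin{equation}
\label{hj}
h_j=\sum_{l\geq 0}\binom{j+1}{2l+1}\beta^{j-2l}
\big(k\beta u^2+\lambda u^4/4\big)^l .
\end{equation}
We have $(a-b)h_j=a^{j+1}-b^{j+1}$ and
$a^{j+1}+b^{j+1}=2(h_{j+1}-\beta h_j)$.

\begin{proposition}
\label{ring}
One has $h_n=h_{n+1}=0$ in $H^*(Z;\ZZ[1/2])$. If $K$ is a field of
characteristic different from two in which $\lambda\neq 0$, then
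\[
H^*(Z;K)=K[u,\beta]/(h_n,h_{n+1}).
\]
\end{proposition}

\begin{proof}
In $H^*(Y)$ we have $a^{n+1}=b^{n+1}=0$. The difference gives $uh_n=0$, so
$h_n=0$ by Lemma \ref{cohZ}. The sum then gives $h_{n+1}=0$.

At a common zero of $h_n$ and $h_{n+1}$ over the algebraic closure of $K$
one has $a=b=0$. Thus $\beta=0$ and $\lambda u^4=0$, so $u=0$. Hence the
two polynomials form a regular sequence. The quotient ring maps onto
$H^*(Z;K)$ and has the same Poincar\'e series.
\end{proof}

\section{Whitehead products and reduced powers}

Our goal in this section and the next is to prove that $k=1$. We start
with the prime two.

\begin{lemma}
\label{odd}
The integer $k$ is odd.
\end{lemma}

\begin{proof}
Pull $W$ back along $S^4\to SM\to Z$, where the first map generates
$\pi_4(SM)$. We get an $S^4$-bundle over $S^4$ with a section. Its
clutching class $\zeta\in\pi_3(SO(4))$ is that of $\RR\oplus\tilde\xi$, so
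it is divisible by $k$. By \cite{JW} the total space is
$(S^4\vee S^4)\cup e^8$, with attaching map
$\pm[\iota_1,\iota_2]\pm\iota_2\circ J(\zeta)$. By Lemma \ref{spheres},
$\Phi$ sends the section $\iota_1$ and the fibre $\iota_2$ to generators
$\pm\iota$ of $\pi_4(M)$. So $[\iota,\iota]\in k\,\pi_7(M)$.

Localized at two, $\pi_7(S^4)$ is the direct sum of $\ZZ_{(2)}\nu$ and
$(\ZZ/4)\Sigma\nu'$, and $[\iota_4,\iota_4]=\pm(2\nu-\Sigma\nu')$
\cite{T}. The 8-cell of $M$ is attached by a map of Hopf invariant
$\pm1$. So $\pi_7(M)\otimes\FF_2$ has order two, and $[\iota,\iota]$ is
its generator.
\end{proof}

Now let $p=2s+1$ be an odd prime and use $\FF_p$-coefficients. Write
$P^1x=\kappa x^{s+1}$, where we take $\kappa=0$ if $p>2n-1$. We have
$P^1u=u^p$ and $P^1e=e^p$. Applying $P^1$ to $a-b=eu$ gives
$\kappa\,eu\,h_s=eu(e^{p-1}+u^{p-1})$, so that
\begin{equation}
\label{steen1}
u\,(\kappa h_s-e^{p-1}-u^{p-1})=0\quad\text{in }H^*(Z;\FF_p).
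\end{equation}
If $p\leq 2n-1$, the bracket has degree at most $4n-4$. By Lemma
\ref{cohZ} we can cancel $u$, and there are no relations between $u$ and
$\beta$ in this degree. So we have an identity of polynomials
\begin{equation}
\label{steen2}
\kappa h_s=(4k\beta+\lambda u^2)^s+u^{p-1}
\quad\text{in }\FF_p[u,\beta],\qquad p\leq 2n-1.
\end{equation}
Setting $u=0$ we find that $\kappa=2k^s$ for these primes.

\begin{lemma}
\label{lambda}
If $k=1$ and $p\leq 2n-1$ is an odd prime, then $\lambda\equiv-1$ mod $p$.
\end{lemma}

\begin{proof}
We have $\kappa=2$. For $p=3$, equation (\ref{steen2}) reads
$4\beta=4\beta+(\lambda+1)u^2$. For $p\geq 5$ we compare the coefficients
of $\beta^{s-1}u^2$. By (\ref{hj}) this gives
$s(s^2-1)/3=s4^{s-1}\lambda$. Since $s\equiv-1/2$ and $4^s\equiv 1$, the
result follows.
\end{proof}

\begin{proposition}
\label{small}
If an odd prime $p$ divides $k$, then $\lambda\not\equiv 0$ mod $p$ and
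$p\geq 4n-1$.
\end{proposition}

\begin{proof}
We work with $\FF_p$-coefficients. Note that $\kappa=0$ and
$e^2=\lambda u^2$.

{\bf Claim 1}: $\lambda\neq 0$.

For $p\leq 2n-1$ this follows from (\ref{steen2}), which gives
$\lambda^s=-1$. Assume that $p>2n-1$ and $\lambda=0$. Then $e^2=0$ and
$h_n=(n+1)\beta^n$, so $\beta^n=0$. The class $w=\frac n2\beta^{n-1}e$
therefore satisfies $uw=a^n$ and $aw=0$.

Taking mapping cylinders of the vertical maps in (\ref{square}) we get a
map of pairs $(D(\rho^*L),\tilde Y)\to(D(TM),SM)$. Let $U_L$ and $U$ be
the Thom classes, and write the image of $U$ as $w'U_L$. Restricting to
the zero sections gives $uw'=\pm(n+1)a^n$. By Lemma \ref{cohZ}, $u$ is
injective on $H^{4n-2}(Y)$. So $w'=\pm(n+1)w$, and $xU$ maps to
$aw'U_L=0$.

On the other hand, $xU=\delta\omega$ for a non-zero class
$\omega\in H^{4n+3}(SM)$. Its pullback to the $S^2$-bundle $\tilde Y$ is
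non-zero. The coboundary of this pullback is non-zero too, because
$H^{4n+3}(Y)=0$. This contradiction proves Claim 1.

{\bf Claim 2}: $u^{p+1}=0$ in $H^*(Z)$.

Equation (\ref{steen1}) gives $(\lambda^s+1)u^p=0$. Applying $P^1$ to
$e^2=\lambda u^2$ gives $\lambda(\lambda^s-1)u^{p+1}=0$. One of
$\lambda^s\pm1$ is non-zero, so Claim 2 follows.

Since $u^4\neq 0$ we have $p>3$. Choose $d\in\overline\FF_p$ with
$d^2=\lambda/4$. The polynomials $h_j$ are then obtained by substituting
$a=\beta+du^2$ and $b=\beta-du^2$, and
$\overline\FF_p[u^2,\beta]=\overline\FF_p[a,b]$. By Proposition
\ref{ring} and Claim 2, $(a-b)^{s+1}$ lies in the ideal $(h_n,h_{n+1})$.
Hence $(a-b)^{s+2}$ lies in $(a^{n+1},b^{n+1})$. All its binomial
coefficients are non-zero since $s+2<p$. So $s+2\geq 2n+1$, which means
that $p\geq 4n-1$.
\end{proof}

\section{The doubling map}

In this section we exclude the large primes by using the second critical
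manifold. Cohomology has rational coefficients. We have
$H^*_{S^1}(M)=\QQ[x,v]/(x^{n+1})$, where $v\in H^2(BS^1)$ is the class
which pulls back to $u$ in $H^*_{S^1}(S_1)=H^*(Z)$. Define a linear map
$\partial:\QQ[x,v]\to\QQ[u,\beta]$ by
\[
\partial g=\frac{g(a,u)-g(b,u)}{a-b},\qquad\text{that is}\qquad
\partial(x^jv^l)=h_{j-1}u^l .
\]

\begin{lemma}
\label{double}
There is a class $\varepsilon\in H^{4n+2}(Z)$ with the following property.
If $g\in\QQ[x,v]$ and $u\,\partial g=0$ in $H^*(Z)$, then
$u\,\partial\big(g(x,v/2)\big)$ lies in the ideal of $H^*(Z)$ generated by
$\varepsilon$.
\end{lemma}

\begin{proof}
Put $X_j=\{E<j^2\}$ and $X_j^+=X_j\cup S_j$. The inclusions $M\subset X_1$
and $X_1^+\subset X_2$ induce isomorphisms in equivariant cohomology. By
excision to an invariant tubular neighbourhood of $S_j$, the group
$H^*_{S^1}(X_j^+,X_j)$ is a module over $H^*_{S^1}(S_j)=H^*(Z)$. It is
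free on a Thom class $U_j$, with $|U_1|=3$ and $|U_2|=4n+5$. The
coboundary
\[
\delta_1:H^*_{S^1}(M)\to H^{*+1}_{S^1}(X_1^+,X_1)
\]
is pullback along the attaching map followed by the coboundary of the pair
$(D(\xi),Y)$. Up to sign it is therefore given by
\[
\delta_1g=\rho_*\big(g(a,u)\big)U_1=u\,\partial g\;U_1 .
\]

Define $\psi:\Lambda\to\Lambda$ by $\psi(c)(t)=c(2t)$. This map is
equivariant if the circle acts on the source with double speed. Rationally
this does not change the equivariant cohomology of the source, but we get
$\psi^*v=v/2$. Since $\psi$ is the identity on $M$, we have
$\psi^*g=g(x,v/2)$. Also $\psi$ sends $(X_1^+,X_1)$ to $(X_2^+,X_2)$, and
it is the canonical identification $S_1\to S_2$ on the critical manifolds.
So it sends a small tubular neighbourhood of $S_1$ into one of $S_2$, and
the induced map of the two modules is $H^*(Z)$-linear. Define
$\varepsilon$ by $\psi^*U_2=\varepsilon U_1$.

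If $\delta_1g=0$, then the coboundary $\delta g\in H^*_{S^1}(X_2^+,M)$
restricts to zero on $(X_2,M)$. So it is the image of a class
$\zeta U_2$ with $\zeta\in H^*(Z)$. By naturality,
$\delta_1\psi^*g=\psi^*(\zeta U_2)=\zeta\varepsilon U_1$.
\end{proof}

\begin{theorem}
\label{kone}
One has $k=1$.
\end{theorem}

\begin{proof}
Assume that a prime $p$ divides $k$. By Lemma \ref{odd} and Proposition
\ref{small}, $p\geq 4n-1\geq 23$ and $\lambda\not\equiv 0$ mod $p$. In
particular Proposition \ref{ring} applies over $\QQ$.

We describe homogeneous polynomials by setting $u=v=1$. Let $\Pol_j$ be
the space of polynomials in $\beta$ of degree at most $j$. For $i=0,1$ we
have
\[
H^{4n+4+4i}(Z)=\Pol_{n+1+i}/\Rel_i,\qquad
\Rel_i=\Pol_{1+i}\,h_n+\Pol_i\,h_{n+1}.
\]
Note that $h_{n+2}=2\beta h_{n+1}-ab\,h_n$ lies in $\Rel_1$.

Put $m=n+1$. By (\ref{hj}), $\partial x^j=h_{j-1}$ has degree $j-1$ and
leading coefficient $j$. Since $p>m+2$, there are polynomials
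$G_i\in\ZZ_{(p)}[x]$ of degree $m+1+i$ such that
\begin{equation}
\label{Gi}
\partial G_i=\tfrac12(a^{m+i}+b^{m+i})=h_{m+i}-\beta h_{m+i-1}\in\Rel_i,
\qquad i=0,1.
\end{equation}
Put $\Psi_i=\partial\big(G_i(4x)\big)\in\ZZ_{(p)}[\beta]$.

{\bf Claim 1}: The following eight polynomials are linearly dependent over
$\QQ$:
\begin{equation}
\label{eight}
h_n,\ \beta h_n,\ \beta^2h_n,\ h_{n+1},\ \beta h_{n+1},\
\Psi_0,\ \beta\Psi_0,\ \Psi_1 .
\end{equation}

Let $G_i^-$ consist of the terms of $G_i$ of degree at most $n$. For each
omitted monomial $x^j$ we have $\partial x^j\in\Rel_i$. So replacing $G_i$
by $G_i^-$ changes neither $\partial G_i$ nor $\Psi_i$ modulo $\Rel_i$.
Consider the homogeneous polynomial $g_i=v^{2n+3+2i}G_i^-(x/v^2)$. By
(\ref{Gi}) we have $u\,\partial g_i=0$ in $H^{4n+4+4i}(Z)$. The class
$u\,\partial(g_i(x,v/2))$ is a non-zero rational multiple of the class of
$\Psi_i$. So Lemma \ref{double} shows that
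\[
\Psi_0\in\QQ\,u\varepsilon,\qquad
\Psi_1\in\QQ\,u^3\varepsilon+\QQ\,u\beta\varepsilon .
\]
Thus $u^2\Psi_0$, $\beta\Psi_0$ and $\Psi_1$ span a subspace of dimension
at most two in $H^{4n+8}(Z)=\Pol_{n+2}/\Rel_1$. Claim 1 follows.

{\bf Claim 2}: The polynomials (\ref{eight}) are linearly independent
mod $p$.

We reduce mod $p$ and choose $d\in\overline\FF_p$ with
$d^2=\lambda/4\neq 0$. Since $p\mid k$, we may take $a=\beta+d$ and
$b=\beta-d$. Equation (\ref{Gi}) becomes
\[
G_i(\beta+d)-G_i(\beta-d)=d\big((\beta+d)^{m+i}+(\beta-d)^{m+i}\big).
\]
We substitute $4\beta\pm d$ and $4\beta\pm 3d$ for $\beta$ and add the four
equations. The left hand sides add up to $G_i(4a)-G_i(4b)=2d\,\Psi_i$, so
\[
4^{-m-i}\Psi_i=\tfrac12(a^{m+i}+b^{m+i})
+(\beta+\tfrac d2)^{m+i}+\beta^{m+i}+(\beta-\tfrac d2)^{m+i}.
\]
Now put $\beta=dt/2$ and use the notation of Lemma \ref{indep}. The first
five polynomials in (\ref{eight}) have the same span as $F_-$, $tF_-$,
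$t^2F_-$, $F_+$, $tF_+$. Modulo this span the last three are non-zero
multiples of $S$, $tS$ and $tS+D$. So Claim 2 follows from Lemma
\ref{indep}.

The two claims contradict each other. Thus no prime divides $k$, and
$k\geq 0$ gives $k=1$.
\end{proof}

\section{The top cell}

We construct maps from $\hp^{n-1}$ by the following piece of obstruction
theory.

\begin{lemma}
\label{obstr}
Let $R$ be $\ZZ$ or $\ZZ_{(p)}$, and let $f:X\to B$ be a map of
1-connected $R$-local spaces of finite type over $R$. Assume that
$H^*(B;R)$ is free and concentrated in even degrees. Assume also that
$f^*$ is bijective in degrees below $4n$, and surjective in degree $4n$
with kernel generated by a class $h\neq 0$. Then there is an element
$\vartheta\in\pi_{4n-1}(X)$ such that for each $j:\hp^n\to B$, the
restriction of $j$ to $\hp^{n-1}$ has a lift $\tilde\jmath$ to $X$ with
\[
\tilde\jmath\circ\gamma=\langle j^*h,[\hp^n]\rangle\,\vartheta .
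\]
\end{lemma}

\begin{proof}
The group $H^l(B,X;R)$ vanishes for $l<4n$ and for $l=4n+1$, and it is
free on $h$ for $l=4n$. So $(B,X)$ is $(4n-1)$-connected and
$\pi_{4n}(B,X)\cong H_{4n}(B,X)\cong R$, with a generator dual to $h$. Let
$\vartheta$ be the boundary of this generator. We can deform $j$ to a map
$(\hp^n,\hp^{n-1})\to(B,X)$. The top cell then represents
$\langle j^*h,[\hp^n]\rangle$ times the generator.
\end{proof}

The Hopf fibration gives a splitting
$\pi_{4n-1}(\hp^{n-1})=\ZZ\gamma\oplus T$. Here
$T\cong\pi_{4n-2}(S^3)$ is finite and consists of suspensions mapped into
the bottom cell $S^4$.

\begin{proposition}
\label{skeleton}
1) There is a degree one map $g_0:\hp^{n-1}\to M$ such that
$g_0\circ\gamma$ is divisible by $n+1$ in $\pi_{4n-1}(M)$.

2) Any degree one map $g:\hp^{n-1}\to M$ extends to a homotopy equivalence
$\hp^{n-1}\cup_{\gamma+\epsilon}e^{4n}\to M$ with $\epsilon\in T$. The map
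$g_*:T\to\pi_{4n-1}(M)$ is an isomorphism, and
$g\circ\gamma=-g_*\epsilon$.
\end{proposition}

\begin{proof}
1) By Theorem \ref{kone}, Lemma \ref{obstr} applies to
$P:SM\to\hp^\infty$ with $h=(n+1)z^n$. Take $j$ to be the inclusion and
put $g_0=\pi\circ\tilde\jmath$.

2) The relative homology of $g$ is a single $\ZZ$ in degree $4n$. So $g$
extends to an equivalence $\hp^{n-1}\cup_\phi e^{4n}\to M$. The value of
$z^n$ on the top cell defines a homomorphism
$\pi_{4n-1}(\hp^{n-1})\to\ZZ$. It sends $\gamma$ to a generator and
vanishes on $T$. Since $x^n$ is a generator, we may take
$\phi=\gamma+\epsilon$. The rest follows from
$\pi_{4n-1}(M)=(\ZZ\gamma\oplus T)/\ZZ\phi$.
\end{proof}

The next result is where we use that geodesics can be reversed.

\begin{proposition}
\label{oddprime}
Let $p$ be an odd prime with $p(p-1)\nmid 2n$. Then there is a degree one
map $g:\hp^{n-1}\to M_{(p)}$ with $g\circ\gamma=0$.
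\end{proposition}

\begin{proof}
By Serre's theorem, the first $p$-torsion in $\pi_*(S^3)$ is in degree
$2p$. So $T_{(p)}=0$ for $p>2n-1$, and we may assume that $p\leq 2n-1$.
Put $R=\ZZ_{(p)}$. Let ${\mathcal O}\subset\pi_{4n-1}(M)_{(p)}$ be the set
of all $g\circ\gamma$, where $g:\hp^{n-1}\to M_{(p)}$ has degree one.

{\bf Claim 1}: ${\mathcal O}$ is a coset of a subgroup.

The map $g_0$ is $(4n-1)$-connected. So the degree one maps are the maps
$g_0\circ t$, where $t$ runs through the group of degree one
self-equivalences of $\hp^{n-1}_{(p)}$. Such a $t$ is rationally homotopic
to the identity, so $t_*\gamma=\gamma+\tau(t)$ with $\tau(t)\in T_{(p)}$.
It is the identity on $\pi_4$, and hence on $T_{(p)}$. Thus $\tau$ is a
homomorphism, and
${\mathcal O}=g_0\circ\gamma+g_{0*}(\operatorname{im}\tau)$.

{\bf Claim 2}: There is a class $\theta\in\pi_{4n-1}(M)_{(p)}$ with the
following property. For each integer $c$ there is a $w_c\in R$ such that
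\[
w_c\,\theta\in{\mathcal O},\qquad
w_c\equiv 1+c^2+\dots+c^{2n}\pmod p .
\]

Since $k=1$ we have $\beta=(e^2-\lambda u^2)/4$, so $R[u,e]\to H^*(Y;R)$
is surjective. By Lemma \ref{lambda},
\begin{equation}
\label{squares}
a\equiv(u+e)^2/4,\qquad b\equiv(u-e)^2/4\pmod p
\end{equation}
in $R[u,e]$. In particular $h_n$ is not divisible by $p$. Comparing ranks
by Lemma \ref{cohZ}, we see that the surjection is bijective below degree
$4n$ and that its kernel in degree $4n$ is generated by $h_n$.

A reflection in $O(2)$ inverts the rotations, so $r^*u=-u$. The involution
$r$ comes from a vector bundle map of $\xi$. So it commutes with $A$, and
$r^*e=\pm e$. Since $r$ fixes $a$, it fixes $a-b=eu$, and thus $r^*e=-e$.

Put $\bar Y=Y/r$, and let $\Gamma$ be the semidirect product of
$S^1\times S^1$ with a group of order two acting by inversion. By the
transfer, $2u$ and $2e$ come from classes in the second cohomology of
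$\bar Y$ with sign-twisted integer coefficients. These two classes define
a map $f:\bar Y\to B\Gamma$. We identify $H^*(B\Gamma;R)$ with the
invariants of $R[u,e]$ under $(u,e)\mapsto(-u,-e)$. Then $f^*$ is the
invariant part of the surjection above.

The fundamental groups of $\bar Y$, $B\Gamma$ and $BO(2)$ have order two.
By \cite[VII.3.2]{BK} the $R$-completions of these spaces are 1-connected
and have the same $R$-homology as the spaces themselves. So Lemma
\ref{obstr} applies to $f:\bar Y_{(p)}\to B\Gamma_{(p)}$ with $h=h_n$. It
gives a class $\vartheta$. Since $\sigma r=\sigma$ we have a map
$\bar\sigma:\bar Y_{(p)}\to M_{(p)}$, and we put
$\theta=\bar\sigma_*\vartheta$.

The maps $BO(2)\to BSO(3)\leftarrow BS^3$ are $R$-homology equivalences.
So $BO(2)_{(p)}\simeq\hp^\infty_{(p)}$. Under this equivalence $y^2=4z$,
where $y$ is the Euler class on $BSO(2)$. Consider the homomorphism
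$O(2)\to\Gamma$ which is given by $\zeta\mapsto(\zeta^{1+c},\zeta^{1-c})$
on the circle and preserves the involutions. It sends $2u$ to $(1+c)y$ and
$2e$ to $(1-c)y$. By (\ref{squares}), the induced map
$\hp^\infty_{(p)}\to B\Gamma_{(p)}$ sends $a$ to $a_cz$ and $b$ to $b_cz$,
where $a_c\equiv 1$ and $b_c\equiv c^2$ mod $p$.

The unit $1/a_c\in R$ is a $p$-adic square. By Sullivan \cite{Su}, the
$p$-completion of $\hp^\infty$ has a self-map of any degree which is the
square of a $p$-adic unit. The arithmetic square then gives a self-map of
$\hp^\infty_{(p)}$ of degree $1/a_c$, see also \cite{Rec}. Precomposing
with it and restricting, we get a map $j:\hp^n\to B\Gamma_{(p)}$ with
\[
j^*a=z,\qquad j^*h_n=w_cz^n,\qquad w_c=\sum_{l=0}^n(b_c/a_c)^l .
\]
The map $\bar\sigma\circ\tilde\jmath$ has degree one and sends $\gamma$ to
$w_c\theta$. This proves Claim 2.

We have $w_0\equiv 1$. If $p\nmid n$, then $w_1-w_0\equiv n$ is a unit. If
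$p\mid n$, then $p-1$ does not divide $2n$ by assumption. A primitive root
$c$ mod $p$ then has $c^{2n}\not\equiv 1$, and
\[
w_c-w_0\equiv c^2(c^{2n}-1)/(c^2-1)
\]
is a unit. In both cases the subgroup in Claim 1 contains a unit multiple
of $\theta$. It is a finite $p$-group, so it contains $w_0\theta$. Since
$w_0\theta\in{\mathcal O}$, we conclude that $0\in{\mathcal O}$.
\end{proof}

\section{The results}

We need two facts about the groups $\pi_l(S^3)$ with $l>3$. Their
2-torsion is annihilated by $4$ \cite{J}, and their $p$-torsion is
annihilated by $p$ when $p$ is odd \cite{Se}.

\begin{theorem}
\label{main}
Let $M$ be a 1-connected Zoll manifold with the integral cohomology ring
of $\hp^n$, where $n\geq 6$. Then
\[
M\simeq\hp^{n-1}\cup_{\gamma+\epsilon}e^{4n}
\]
for a class $\epsilon\in\pi_{4n-1}(\hp^{n-1})$ with $d_n\epsilon=0$. In
particular $M$ and $\hp^n$ are homotopy equivalent after inverting $d_n$.
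If $n\equiv 3$ mod $4$ and no odd prime $p$ satisfies $p(p-1)\mid 2n$,
then $M$ is homotopy equivalent to $\hp^n$.
\end{theorem}

\begin{proof}
For each prime $p$ we choose a degree one map $g_p:\hp^{n-1}\to M_{(p)}$.
If $p$ is odd and $p(p-1)\nmid 2n$, we take the map from Proposition
\ref{oddprime}. Otherwise we take the localization of $g_0$.

The rational homotopy of $M$ is concentrated in degrees $4$ and $4n+3$, so
the maps $g_p$ all have the same rationalization. For a finite complex $X$
and a 1-connected space $M$ of finite type, $[X,M]$ is the pullback of the
sets $[X,M_{(p)}]$ over $[X,M_\QQ]$ \cite[II.5]{HMR}. So there is a degree
one map $g:\hp^{n-1}\to M$ which localizes to $g_p$ for every $p$.

Consider $g\circ\gamma$ in $\pi_{4n-1}(M)\cong\pi_{4n-2}(S^3)$. Its
2-primary component is divisible by $n+1$, so it is annihilated by
$4/\gcd(4,n+1)$. At an odd prime $p$ the component is annihilated by $p$,
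and it is zero unless $p(p-1)\mid 2n$. Thus $d_n(g\circ\gamma)=0$, and
Proposition \ref{skeleton} gives the first statement.

After inverting $d_n$ we have $g\circ\gamma=0$. So $g$ extends over
$\hp^n$, and the extension is an isomorphism on cohomology. The last
statement is the case $d_n=1$.
\end{proof}

\begin{corollary}
If $d_n=1$, then every 1-connected Zoll manifold of dimension $4n$ is
homotopy equivalent to $S^{4n}$, $\cp^{2n}$ or $\hp^n$. The set of such
$n$ contains every prime $n\equiv 3$ mod $4$ with $n\geq 7$, and it has
positive lower density.
\end{corollary}

\begin{proof}
Note that $d_n=1$ forces $n\geq 7$. By the Bott--Samelson theorem the
manifold has the cohomology ring of one of the three spaces. The Hurewicz
theorem settles the first case, a map to $\cp^\infty$ settles the second,
and Theorem \ref{main} settles the third.

An integer $n\equiv 3$ mod $4$ has $d_n>1$ only if it is divisible by
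$p(p-1)/2$ for a prime $p\equiv 3$ mod $4$. For $n$ prime this happens
only when $n=3$. Among all $n\equiv 3$ mod $4$ it happens on a set of
relative upper density at most
$1/3+\sum_{l\geq 7}2/(l(l-1))=2/3$.
\end{proof}

\section{Appendix: A linear independence lemma}

\begin{lemma}
\label{indep}
Let $m\geq 7$, and let $K$ be a field of characteristic
$p>\max(19,m+2)$. In $K[t]$ put
\begin{align*}
F_\pm&=(t+2)^m\pm(t-2)^m,\\
S&=(t+1)^m+t^m+(t-1)^m,\\
D&=(t+1)^m-(t-1)^m .
\end{align*}
Then $F_-$, $tF_-$, $t^2F_-$, $F_+$, $tF_+$, $S$, $tS$, $D$ are linearly
independent.
\end{lemma}

\begin{proof}
The polynomials $F_-$, $tF_+$, $t^2F_-$, $tS$, $D$ have the parity of
$m+1$ under $t\mapsto-t$. The other three have the opposite parity, and
after multiplication by $t$ they are among these five. So it suffices to
consider a relation
\[
\alpha_1F_-+\alpha_2\,tF_++\alpha_3\,t^2F_-+\alpha_4\,tS+\alpha_5D=0 .
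\]
For $0\leq i\leq 4$ the coefficients of $t^{m+1-2i}$ in the five
polynomials are
\[
4^i\binom m{2i-1},\quad 2\cdot4^i\binom m{2i},\quad
4^{i+1}\binom m{2i+1},\quad 2c_i\binom m{2i},\quad 2\binom m{2i-1},
\]
where $c_0=3/2$ and $c_i=1$ for $i>0$. We divide by the unit
$2\binom{m+2}{2i+1}/\big((m+1)(m+2)\big)$ and obtain
\[
4^iQ(i)+c_i(2i+1)\ell(i)=0,\qquad 0\leq i\leq 4,
\]
where
\begin{align*}
Q(i)&=\alpha_1\,i(2i+1)+\alpha_2(2i+1)(m+1-2i)
+2\alpha_3(m+1-2i)(m-2i),\\
\ell(i)&=\alpha_4(m+1-2i)+2\alpha_5\,i .
\end{align*}

Write $\ell(i)=\ell_0+\ell_1i$. The five values of $-256\,Q(i)$ are then
\[
\ell_0\,(384,192,80,28,9)+\ell_1\,(0,192,160,84,36).
\]
Since $Q$ is quadratic, the two third differences of this sequence vanish:
\[
-20\ell_0+180\ell_1=0,\qquad -27\ell_0+72\ell_1=0 .
\]
The determinant is $3420=2^2\cdot3^2\cdot5\cdot19$, so $\ell=0$. This
gives $\alpha_4=\alpha_5=0$ and $Q=0$. Evaluating $Q$ at $i=-1/2$ gives
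$\alpha_3=0$, and evaluating at $i=(m+1)/2$ gives $\alpha_1=0$. Hence also
$\alpha_2=0$.
\end{proof}

\end{document}
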